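# THE DETECTION LIMIT FOR VARIABLE SELECTION WITH ERROR CONTROL

Claude

*Autonomous unpublished manuscript*

How large must a regression coefficient be before a procedure that controls the type I error can be relied on to select it? We study this question for $s$-sparse linear models with $p\ge n^{1+\gamma}$ covariates whose covariance is unknown. For $s\le n/(\log p)^{3+\gamma}$ the answer, in units of the noise level, is of order
$$\sqrt{\frac{\log p}{n}}+\frac sn\log\Bigl(e+\frac{p\log p}{s^2}\Bigr).$$
Thus the term $s\log p/n$ in the theory of the debiased lasso can be lowered to $s/n$, and no further, once $s\ge\sqrt{p\log p}$. When $p\ge n^{3/2+\gamma}$ we find the exact order for every $s$ up to a constant multiple of $n/\log p$, and a third term appears. The limit is attained by a three-stage screen and clean procedure.

**1. Introduction.** Error control for high-dimensional variable selection can be obtained by data splitting [Wasserman and Roeder (2009), Meinshausen, Meier and Bühlmann (2009)] or by debiasing [Zhang and Zhang (2014), van de Geer et al. (2014), Javanmard and Montanari (2014, 2018)]. Wasserman and Roeder showed that their screen and clean method controls the type I error asymptotically and is consistent. Their theorems take the number of nonzero coefficients to be bounded and their sizes to be fixed, and they left optimality as an open question. This paper removes both restrictions and identifies the smallest coefficient that can be detected.

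We observe $3n$ independent pairs from the model
$$Y_i=X_i^T\beta+\varepsilon_i,\qquad X_i\in\mathbb R^p,\quad \varepsilon_i\sim N(0,\sigma^2).\tag{1}$$
Write $D=\{j:\beta_j\ne0\}$ and $D_\psi=\{j:|\beta_j|\ge\psi\sigma\}$. Let $\mathcal P$ be the class of models with $|D|\le s$ specified below. For fixed $0<\alpha<1/2$, we seek a procedure $\widehat D_n$ with
$$\inf_{\mathcal P}\mathbb P(\widehat D_n\subset D)\ge1-\alpha\qquad\text{and}\qquad\inf_{\mathcal P}\mathbb P(D_\psi\subset\widehat D_n)\ge1-\alpha.\tag{2}$$
The *detection limit* $\psi_n^*$ is the infimum of the $\psi$ for which (2) is possible. The nonzero coefficients may be arbitrarily small. This distinguishes (2) from support recovery under a promised minimum signal [Wainwright (2009)].

Thresholding a debiased lasso gives
$$\psi_n^*\le C\Bigl(\sqrt{\frac{\log p}n}+\frac{s\log p}n\Bigr).\tag{3}$$
Cai and Guo (2017) showed that the second term is unavoidable when $s\le p^c$ with $c<1/2$. A restriction of this form is also imposed by Bradic, Fan and Zhu (2022) and Xie and Huang (2026). For larger $s$ these lower bounds stall near $\sqrt p/n$, which leaves a polynomial gap. Verzelen and Gassiat (2018), Kong and Valiant (2018) and Lu (2026) study the cost of an unknown covariance when $\beta$ is dense. To our knowledge the range $\sqrt p\le s\le n/\log p$ has remained open.

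We prove that, for $p\ge n^{1+\gamma}$ and $s\le n/(\log p)^{3+\gamma}$,
$$\psi_n^*\asymp\sqrt{\frac{\log p}{n}}+\frac sn\log\Bigl(e+\frac{p\log p}{s^2}\Bigr).\tag{4}$$
This improves both the upper and the lower bound. For example, if $p=n^{1.2}$ and $s=n^{0.9}$, earlier results place $\psi_n^*$ between about $n^{-0.4}$ and $n^{-0.1}\log n$, and the true order is $n^{-0.1}$. We also show that (4) can fail for larger $s$, and we find the formula that replaces it when $p\ge n^{3/2+\gamma}$.

The procedure keeps the three-way split of Wasserman and Roeder, but screening is now allowed to miss variables. The cleaning stage estimates the total bias caused by the missed variables without identifying them. The procedure uses exhaustive search, so the results concern statistical limits only.

Several ideas are borrowed. Unbiased estimation of an approximating function, and the dual method of moment matching, come from Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011). Collier, Comminges and Tsybakov (2017, 2020) found related changes of rate at $s=\sqrt p$ for sparse normal means. Duplicating a normal sample by adding and subtracting noise appears in Nemirovski (2000). Lemma 3.2 uses the recursive gradient estimate of Nguyen et al. (2017).

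*Notation.* Throughout,
$$\ell=\log p,\qquad \delta=s\ell/n,\qquad x_k=k\log(ep/k).$$
We write $\|\cdot\|$ for the Euclidean or operator norm and $e_j$ for the $j$th coordinate vector. A vector is $k$-sparse if it has at most $k$ nonzero entries. The data are split into groups $\mathcal D_1,\mathcal D_2,\mathcal D_3$ of size $n$. The symbols $X$, $Y$ and $\varepsilon$ refer to the group in use.

*Summary of assumptions.* Fix $K>1$ and $0<\gamma\le1$. Constants $c,C,C_1,\ldots$ depend only on $K$ and $\gamma$ unless we say otherwise.

(A1) In (1), $\varepsilon_i$ is independent of $X_i$, $\sigma>0$ and $|D|\le s$.

(A2) $X_i$ has mean zero and covariance $\Sigma\succeq K^{-1}I$, and $\mathbb E\exp(v^TX_i)\le\exp(K\|v\|^2/2)$ for all $v$.

(A3) $p\ge n^{1+\gamma}$, $s\ge1$, $\delta\le c_0$ and $n\ge n_0$, for a small constant $c_0\le1/2$ and a large constant $n_0$.

The class $\mathcal P$ consists of all models satisfying (A1) and (A2). For normal covariates, (A2) says that the eigenvalues of $\Sigma$ lie in $[K^{-1},K]$. Procedures may depend on $s$, $K$ and $\gamma$, but not on $\Sigma$ or $\sigma$.

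**2. Error control.** The main difficulty in (2) is that many weak variables can together imitate one strong variable. Let $X_1$ and $Y$ be independent standard normals, and let $s-1$ further covariates have the form $h(X_1+Y)+N(0,1)$. Then $\beta_1\approx-sh^2$ when $sh^2$ is small. If $s$ is well below $\sqrt p$, these covariates cannot be told from noise even when $h^2$ is a small multiple of $\ell/n$. This explains the term $s\ell/n$. When $s$ is well above $\sqrt p$, their combined effect is visible although none of them is. The question is how much of that effect can be removed.

To state the answer, let $r_n$ be the solution $r>\ell\sqrt\delta$ of
$$(\ell\sqrt\delta/r)^r=\delta.\tag{5}$$
The left side decreases from 1 to 0 on this range. Substitution shows that $1\le r_n\le\ell$, and that $r_n\le6/\gamma$ if $s\le n/\ell^{3+\gamma}$. Define
$$\rho_n=\sqrt{\frac\ell n}+\frac sn\Bigl\{\log\Bigl(1+\frac{p\ell}{s^2}\Bigr)+r_n\Bigr\}.\tag{6}$$
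The main regimes are as follows.

| Range of $s$ | Order of $\rho_n$ |
|---|---|
| $s\le\sqrt{n/\ell}$ | $\sqrt{\ell/n}$ |
| $\sqrt{n/\ell}\le s\le p^c$, with $c<1/2$ | $s\ell/n$ |
| $\sqrt{p\ell}\le s\le n/\ell^{3+\gamma}$ | $s/n$ |
| $s\ge\max\{\sqrt{p\ell},\ n(\log\ell)^2/\ell^3\}$ | $(s\ell/n)^{3/2}$ |

We call $s\ge\max(\sqrt n,p^{1/3})$ the *dense case*. There $p\le n^3$ and $\sqrt{\ell/n}\le\delta$. In the remaining *sparse case*, $p/s^2\ge p^c$, so $\delta\le C\rho_n$.

**3. Bias and approximation.** This section collects the ingredients of the procedure. All proofs are in Section 5.

3.1. *Pilot estimates.* Let $\widetilde\beta$ minimize $\|Y-Xb\|$ over $s$-sparse $b$, using $\mathcal D_1$. Let $\widetilde\sigma^2=\|Y-X\widetilde\beta\|^2/(n+10\sqrt{n\ell})$. We write "whp" for "with probability at least $1-Cp^{-3}$."

LEMMA 3.1. *Whp, $\|\widetilde\beta-\beta\|\le C\sigma\sqrt\delta$ and*
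$$1\le\sigma^2/\widetilde\sigma^2\le1+C(\delta+\sqrt{\ell/n})\le2.$$

We also need approximate columns of $\Sigma^{-1}$. No sparsity of $\Sigma^{-1}$ is assumed.

LEMMA 3.2. *In the dense case, for each $j_0$ one can compute from $\mathcal D_1$ a vector $m$ such that, whp, $\|m\|\le C$ and $\|\Sigma m-e_{j_0}\|_\infty\le C\sqrt{\ell/n}$.*

Put $\tau=\sqrt n(\Sigma m-e_{j_0})$ and $\mu=\sqrt n(\beta-\widetilde\beta)/\widetilde\sigma$. Given $\mathcal D_1$, the debiased estimate
$$\overline\beta_{j_0}=\widetilde\beta_{j_0}+\frac1n\sum_{i\in\mathcal D_3}m^TX_i(Y_i-X_i^T\widetilde\beta)\tag{7}$$
has bias $\widetilde\sigma\,\tau^T\mu/n$. The sum $\tau^T\mu$ has at most $2s$ nonzero terms and can be of order $s\ell$.

3.2. *Approximation.* We will estimate $\sum_j\phi(\tau_j\mu_j)$, where $\phi$ is close to the identity but very flat at zero. For an integer $r\ge1$ and $0<\omega\le1$, let
$$\phi(z)=4^r\binom{2r}r^{-1}\int_0^z\sin^{2r}\Bigl(\frac{\omega y}{2r}\Bigr)dy=\sum_{d>2r}c_dz^d.\tag{8}$$

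LEMMA 3.3. *For real $z$ and $d>2r$,*
$$|\phi(z)-z|\le\frac{2\pi r}\omega,\qquad|\phi(z)|\le|z|\Bigl(\frac{|z|}r\Bigr)^{2r},\qquad|c_d|\le\frac{\omega^{d-1}}{(d-1)!}.$$

Define Hermite polynomials by $\sum_dH_d(z;v)w^d/d!=\exp(wz-vw^2/2)$. If $Z\sim N(\nu,v)$, then $\mathbb EH_d(Z;v)=\nu^d$.

**4. A multi-stage method and its optimality.**

4.1. *The procedure.* In (8), take $r=\lceil\log(1+p\ell/s^2)+C_3r_n\rceil$ and let $\omega$ be a small constant.

1. Stage I. From $\mathcal D_1$ compute $\widetilde\beta$ and $\widetilde\sigma$. In the dense case also compute $m$ for each $j_0$.

2. Stage II. From the covariates in $\mathcal D_2$, find the $p\times n$ matrix $B$ of least Frobenius norm such that
$$|u^T(n^{-1/2}BX-I)v|\le C_1\sqrt\delta\quad\text{for all $2s$-sparse unit }u,v,\tag{9}$$
$$\|B^Tu\|^2\le C_1(1+x_k/n)\quad\text{for all $k$ and all $k$-sparse unit }u.\tag{10}$$
Take $B=0$ if there is none. In the sparse case, set $\widehat\beta=\widetilde\beta+n^{-1/2}B(Y-X\widetilde\beta)$ and skip stage III. In the dense case, draw $\eta\sim N(0,I_n)$ and set
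$$Z^\pm=B\{(Y-X\widetilde\beta)/\widetilde\sigma\pm\eta\},\qquad v_j=2\|B^Te_j\|^2,\qquad\widehat S=\{j:|Z_j^+|>C_2\sqrt\ell\}.$$

3. Stage III. For each $j_0$, use $\mathcal D_3$ to form $y_i=n^{-1/2}(X_iX_i^Tm-e_{j_0})$ and
$$U_{jd}=n^d\binom nd^{-1}\sum_{i_1<\cdots<i_d}y_{i_1j}\cdots y_{i_dj},$$
which is unbiased for $\tau_j^d$. Set $\widehat\beta_{j_0}=\overline\beta_{j_0}-\widetilde\sigma\widehat Q/n$, where
$$\widehat Q=\sum_{j\in\widehat S}U_{j1}Z_j^-+\sum_{j\notin\widehat S}\ \sum_{d=2r+1}^nc_dU_{jd}H_d(Z_j^-;v_j).\tag{11}$$

The selected set is $\widehat D_n=\{j:|\widehat\beta_j|>C_4\widetilde\sigma\rho_n\}$.

THEOREM 4.1. *Assume* (A1)–(A3). *The constants can be chosen so that, with probability at least $1-1/p$:*

1. $\|\widehat\beta-\beta\|_\infty\le C_4\widetilde\sigma\rho_n\le C_4\sigma\rho_n$.
2. *There are no false selections: $\widehat D_n\subset D$.*
3. *Every $j$ with $|\beta_j|\ge3C_4\sigma\rho_n$ is selected.*

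In particular, $\mathbb P(\widehat D_n=D)\ge1-1/p$ whenever $\min_{j\in D}|\beta_j|\ge3C_4\sigma\rho_n$. For bounded $s$ this threshold is of order $\sigma\sqrt{\ell/n}$.

4.2. *Optimality.* The following lower bound uses only normal covariates.

THEOREM 4.2. *Fix $\alpha'>0$ and assume* (A3), *where $n_0$ may depend on $\alpha'$. Suppose that*
$$s\le n/\ell^{3+\gamma}\qquad\text{or}\qquad p\ge n^{3/2+\gamma}.\tag{12}$$
*There is $c=c(K,\gamma,\alpha')>0$ with the following property. If a procedure satisfies $\inf_{\mathcal P}\mathbb P(\widehat D_n\subset D)\ge1-\alpha$, then some model in $\mathcal P$ has a variable $j$ with*
$$|\beta_j|\ge c\,\sigma\rho_n\qquad\text{and}\qquad\mathbb P(j\in\widehat D_n)\le\alpha+\alpha'.$$
*Without* (12), *the same holds with $r_n$ replaced by $1$ in* (6).

The two theorems combine as follows.

COROLLARY 4.3. *Fix $\alpha<1/2$. Under* (A3) *and* (12), *$\psi_n^*\asymp\rho_n$. In particular,* (4) *holds for $s\le n/\ell^{3+\gamma}$.*

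REMARK 4.4. The exponent 3 in the range of (4) is sharp. If $p=n^{7/4}$ and $s\ell^3/n\to\infty$, then $r_n\ge\ell\sqrt\delta\to\infty$, and (4) is false.

REMARK 4.5. The lower bound $s/n$ is proved for the single coefficient $\beta_1$. Hence, for $\sqrt{p\ell}\le s\le n/\ell^{3+\gamma}$, the optimal length of a confidence interval for $\beta_1$ that is valid over $\mathcal P$ has order $\sigma s/n$. The formula of Cai and Guo (2017) therefore does not extend to this range.

**5. Proofs.** We use Bernstein's inequality [see Vershynin (2018)] in the following form. A sum of $N$ martingale differences with conditional subexponential norms at most $M$ exceeds $CM(\sqrt{Nx}+x)$ in absolute value with probability at most $2e^{-x}$. Thus, if $\widehat\Sigma$ is the average of $N$ matrices $X_iX_i^T$ and $u,v$ are fixed unit vectors,
$$\mathbb P\bigl(|u^T(\widehat\Sigma-\Sigma)v|>C(\sqrt{x/N}+x/N)\bigr)\le2e^{-x}.\tag{13}$$
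Take $N=n$ and apply a union bound over supports and $1/4$-nets. Whp, for all $k$, all $k$-sparse unit $u,v$ and all $M,M'\in\{I,\Sigma^{-1}\}$,
$$|u^TM(\widehat\Sigma-\Sigma)M'v|\le C(\sqrt{x_k/n}+x_k/n).\tag{14}$$
These bounds, and the usual normal and $\chi^2$ bounds, hold with any fixed power of $p$ in place of $p^{-3}$ after enlarging $C$. We intersect polynomially many such events without comment. Note that (A3) gives $n\le p^{1-\gamma/2}$.

PROOF OF LEMMA 3.1. Let $b=\beta-\widetilde\beta$. Let $V$ be the largest norm of the projection of $\varepsilon$ on the span of $2s$ columns of $X$. By a union bound, $V^2\le C\sigma^2s\ell$ whp. We have
$$\|\varepsilon\|^2-V^2\le\|\varepsilon+Xb\|^2\le\|\varepsilon\|^2,$$
and the second inequality gives $\|Xb\|\le2V$. By (14), $\|Xb\|^2\ge n\|b\|^2/(2K)$ if $c_0$ is small. Finally, $|\|\varepsilon\|^2/\sigma^2-n|\le10\sqrt{n\ell}$ whp. Both claims follow. □

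PROOF OF LEMMA 3.2. Let $t_*=\lceil2K^2\log n\rceil$. Take disjoint batches from $\mathcal D_1$ of sizes $n_t=\lfloor n(t^{-2}+t_*^{-1})/4\rfloor$, $1\le t\le t_*$, with second-moment matrices $\widehat\Sigma_t$. Let $\lambda=C'\sqrt{\ell/n}$ with $C'$ large, and let $\mathcal T$ be soft thresholding at level $\lambda/K$. Starting from $m^0=0$, define for $0\le t\le t_*$
$$G^t=-e_{j_0}+\sum_{u=1}^t\widehat\Sigma_u\Delta^u,\qquad m^{t+1}=\mathcal T(m^t-G^t/K),\qquad\Delta^{t+1}=m^{t+1}-m^t.$$
Then $m^t$ depends only on batches before $t$. Also $G^t=\Sigma m^t-e_{j_0}+\sum_{u\le t}\zeta^u$, where $\zeta^u=(\widehat\Sigma_u-\Sigma)\Delta^u$.

Let $\varrho=1-1/(2K^2)$. We show by induction that $\|\Delta^t\|\le\varrho^{t-1}$ whp. This is clear for $t=1$. Suppose it holds up to $t$. Then $\|m^t\|\le2K^2$ and, by (13),
$$\sum_{u\le t}\|\zeta^u\|_\infty\le C\sqrt{\ell/n}\sum_uu\varrho^{u-1}\le\lambda/2.$$
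Hence $m^{t+1}$ is supported on
$$A_t=\{j:|(Km^t-\Sigma m^t+e_{j_0})_j|>\lambda/2\}.$$
So $\Delta^{t+1}$ is supported on $A=A_t\cup A_{t-1}$. This set has at most $C/\lambda^2$ elements and does not depend on batch $t$. By (13) and a net,
$$\|\zeta^t_A\|\le C\sqrt{(|A|+\ell)/n_t}\,\|\Delta^t\|\le\|\Delta^t\|/(2K),$$
because $n_t\ge cn/\ell$, $\ell\le3\log n$ and $C'$ is large. Since $\mathcal T$ is 1-Lipschitz in each coordinate,
$$\|\Delta^{t+1}\|\le\|(I-\Sigma/K)\Delta^t\|+\|\zeta_A^t\|/K\le\varrho\|\Delta^t\|.$$
This completes the induction.

Take $m=m^{t_*}$. Thresholding moves each coordinate by at most $\lambda/K$, so $\|G^{t_*}\|_\infty\le\lambda+K\varrho^{t_*}\le\lambda+K/n$. Therefore $\|\Sigma m-e_{j_0}\|_\infty\le2\lambda$. □

PROOF OF LEMMA 3.3. The derivative $\phi'$ is nonnegative, has period $2\pi r/\omega$ and has mean one. This gives the first bound. The normalizing factor in (8) is at most $2r+1$, so $|\sin y|\le|y|$ gives the second. The integrand is a combination of complex exponentials with frequencies in $[-\omega,\omega]$, and the moduli of the coefficients sum to one. Hence $|c_d|\le(2r+1)\omega^{d-1}/d!$, which gives the third. □

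PROOF OF THEOREM 4.1. Parts 2 and 3 follow from part 1. Condition on $\mathcal D_1$, and assume the conclusions of Lemmas 3.1 and, in the dense case, 3.2. By (14), $n^{-1/2}\Sigma^{-1}X^T$ satisfies (9) and (10) whp, so $B$ does too.

In the sparse case,
$$\widehat\beta-\beta=(n^{-1/2}BX-I)(\beta-\widetilde\beta)+n^{-1/2}B\varepsilon.$$
By (9) and (10), its largest entry is at most $C\sigma(\delta+\sqrt{\ell/n})\le C\widetilde\sigma\rho_n$ whp.

Now take the dense case and fix $j_0$. We have
$$\|\tau\|_\infty\le C\sqrt\ell,\qquad\|\tau\|^2\le Cn,\qquad\|\mu\|^2\le Cs\ell.$$
By Bernstein's inequality, (7) is whp within $C\sigma\sqrt{\ell/n}$ of its mean. It is therefore enough to prove that, whp,
$$|\widehat Q-\tau^T\mu|\le C(sr+\sqrt{n\ell}),\tag{15}$$
and then take a union bound over $j_0$. The choice of $r$ ensures that $e^{-r}\sqrt{p\ell}\le s$.

*Step 1: screening.* Since $\widetilde\sigma\le\sigma$, we may write the noise in $\mathcal D_2$ as $\varepsilon'+\widetilde\sigma\eta'$, with independent $\varepsilon'\sim N(0,(\sigma^2-\widetilde\sigma^2)I)$ and $\eta'\sim N(0,I)$. Then $Z^\pm=\nu+\xi^\pm$, where
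$$\nu=\mu+g,\qquad g=(n^{-1/2}BX-I)\mu+B\varepsilon'/\widetilde\sigma,\qquad\xi^\pm=B(\eta'\pm\eta).$$
Given $X$ and $\varepsilon'$, the vectors $\xi^+$ and $\xi^-$ are independent and normal, with coordinate variances $v_j\le C$.

Let $T$ be the support of $\mu$ together with the indices of the $2s$ largest $|g_j|$. By Lemma 3.1, $\|B\varepsilon'/\widetilde\sigma\|_\infty\le C\sqrt{\delta\ell}$ whp. With (9), this gives
$$|T|\le4s,\qquad\|g_T\|\le C\sqrt{\delta s\ell},\qquad\max_{j\notin T}|g_j|\le C\sqrt{\delta\ell}.\tag{16}$$
Also $\|\xi^\pm\|_\infty\le C\sqrt\ell$ whp. So, for $C_2$ large, $\widehat S\subset T$ and $|\nu_j|\le2C_2\sqrt\ell$ for $j\notin\widehat S$.

Let $Q_1$ be (11) with $U_{jd}$ replaced by $\tau_j^d$. Let $Q_2$ be $Q_1$ with $Z_j^-$ replaced by $\nu_j$ in the first sum, and $H_d(Z_j^-;v_j)$ replaced by $\nu_j^d$ in the second. These are the successive expectations of $\widehat Q$ over $\mathcal D_3$ and over $\xi^-$.

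*Step 2: bias.* For $j\notin\widehat S$ we have $|\tau_j\nu_j|\le C\ell$. By Lemma 3.3, extending the sums over $d$ in $Q_2$ to infinity changes $Q_2$ by at most 1. Hence
$$|Q_2-\tau^T\mu|\le1+\sum_{j\in T}|\tau_jg_j|+\sum_{j\in T}|\phi(\tau_j\nu_j)-\tau_j\nu_j|+\sum_{j\notin T}|\phi(\tau_jg_j)|.$$
Put $x=\ell\sqrt\delta<r_n$. The first sum is at most $Csx$ by (16), and the second is at most $8\pi sr/\omega$. For the third, $|\tau_jg_j|\le Cx$ and $\sum_{j\notin T}\tau_j^2g_j^2\le Cn\delta\ell=Csx^2/\delta$. Lemma 3.3 and (5) give
$$\sum_{j\notin T}|\phi(\tau_jg_j)|\le\frac{sr}\delta\Bigl(\frac{Cx}r\Bigr)^{2r+1}\le\frac{sr}\delta\Bigl(\frac x{r_n}\Bigr)^{r_n}=sr,$$
provided $C_3$ is large. Thus $|Q_2-\tau^T\mu|\le Csr/\omega$.

*Step 3: bounds on the polynomials.* Let $a>0$ be a small constant, to be fixed in Steps 4 and 5 independently of $\omega$. Let $E_d$ be the $d$th elementary symmetric polynomial. There is $A=A(a)$ such that, for $2\le d\le n$, each of
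$$|z|^{d-2},\qquad|H_d(z;v_j)|,\qquad|H_d'(z;v_j)|,\qquad n^d\binom nd^{-1}|E_{d-1}(z_1,\ldots,z_{n-1})|\tag{17}$$
is at most $A^dd^{d/2}e^{az^2}$. In the last expression, $z=\sum z_i$ and we require $\sum z_i^2\le C$.

The first bound is calculus. For the others, apply Cauchy's estimate on $|w|=\sqrt d$ to the generating functions, and use
$$\Bigl|\prod_i(1+wz_i)\Bigr|\le\exp\Bigl(|w||z|+\tfrac12|w|^2\sum_iz_i^2\Bigr),\qquad n^d\binom nd^{-1}\le d^d,\qquad\sqrt d|z|\le az^2+\frac d{4a}.$$
Choose $\omega$ so that $2eA^2\omega^{2/3}\le1/2$. Lemma 3.3 then yields
$$\sum_{d>2r}|c_d|A^{2d}d^d\le\sum_{d>2r}2^{-d}\le e^{-r}.\tag{18}$$

*Step 4: noise from stage II.* The terms with $j\in\widehat S$ contribute at most $C\|\tau_T\|\sqrt\ell\le C\sqrt{n\ell}$ to $Q_1-Q_2$ whp, by (10). Let $G$ be the rest of $Q_1$, viewed as a function of $\eta'-\eta$. Its gradient is $B^Tw$, where (17) and (18) give
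$$|w_j|\le\tau_j^2W,\qquad W=e^{-r}p^{Ca}\exp(2a\|\xi^-\|_\infty^2).$$
Split $w$ into groups of $n$ coordinates in decreasing order of magnitude, and apply (10) to each group. This gives
$$\|B^Tw\|\le C\sqrt\ell\,(\|w\|+\|w\|_1/\sqrt n)\le C\ell\sqrt n\,W.$$

For a polynomial $G$ of a standard normal vector, $\|G-\mathbb EG\|_{L^q}\le C_q\|\,\|\nabla G\|\,\|_{L^q}$ for $q\ge1$ [Pisier (1986)]. Take $q=24/\gamma$. Since $\mathbb E\exp(c\|\xi^-\|_\infty^2)\le2p$, Jensen's inequality gives $\|W\|_{L^q}\le e^{-r}p^{Ca}$ for small $a$. As $n\le p^{1-\gamma/2}$, we obtain
$$\|G-\mathbb EG\|_{L^q}\le e^{-r}p^{1/2-\gamma/8}$$
for small $a$ and large $n$. By Markov's inequality, $|G-\mathbb EG|\le e^{-r}\sqrt p\le s$ whp.

*Step 5: noise from stage III.* Condition on stage II. By (13), the terms with $j\in\widehat S$ contribute at most $C\|Z_T^-\|\sqrt\ell\le C\sqrt{n\ell}$ to $\widehat Q-Q_1$ whp.

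The rest of $\widehat Q$ is affine in each $y_i$, and $\mathbb Ey_i=\tau/n$. Its martingale differences are therefore $(y_i-\tau/n)^Tw^{(i)}$, where $w^{(i)}$ is its gradient in $y_i$ with $y_{i+1},\ldots,y_n$ set equal to $\tau/n$.

Each $\sum_iy_{ij}^2$ is an average of $n$ independent variables with all moments bounded. Since $p\le n^3$, Markov's inequality with a high moment gives $\max_j\sum_iy_{ij}^2\le C$ whp. By (17) and (18),
$$|w_j^{(i)}|\le e^{-r}\exp\{a(Z_j^-)^2+a(t_j^{(i)})^2\}1\{j\notin\widehat S\},\qquad t^{(i)}=\sum_{i'<i}y_{i'}+\frac{n-i}n\tau.\tag{19}$$

Let $z$ be $Z^-_{\widehat S^c}$ or any $t^{(i)}$. Whp $\|z\|_\infty\le C\sqrt\ell$, by Step 1 or (13). For $k\ge n$ and any $k$-sparse unit vector $u$, (10) and (14) give, whp,
$$|u^TZ^-|\le C\sqrt n\,\|B^Tu\|\le C\sqrt{x_k},\qquad|u^Tt^{(i)}|\le\frac{\|Xu\|\|Xm\|}{\sqrt n}+C\sqrt n\le C\sqrt{x_k}.$$
For $k<n$ we have $\log(ep/k)\ge\gamma\ell/2$. So, for every $k$, the $k$th largest $z_j^2$ is at most $C\log(ep/k)$. For small $a$ it follows that
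$$\sum_je^{4az_j^2}\le\sum_{k\le p}(ep/k)^{1/2}\le4p.$$

By (19) and the Cauchy–Schwarz inequality, $\|w^{(i)}\|\le2e^{-r}\sqrt p$ for all $i$ whp. Multiply the $i$th martingale difference by the indicator of the $i$th of these inequalities, which depends only on the past. Its conditional subexponential norm is then at most $Ce^{-r}\sqrt{p/n}$. Bernstein's inequality bounds the sum by $Ce^{-r}\sqrt{p\ell}\le Cs$ whp. This proves (15). □

We turn to the lower bound, and reuse the letters that were local to the preceding proofs. From now on $N=3n$, $k=\lceil\ell\rceil$, $\kappa>0$ is a small constant and TV is total variation distance.

LEMMA 5.1.

1. *Suppose two laws on $[-t,t]$, with $t^2\le e^{-5}\ell$, share their first $k$ moments. Then their convolutions with $N(0,1)$ are within $p^{-2}$ in* TV.
2. *Let $z$ be a standard normal vector plus an independent shift. With probability $q\le1/2$ the shift is "active" and has norm at most $t$, and otherwise it is zero. Then $\widehat q=\mathbb P(\text{active}\mid z)$ satisfies $\mathbb E\widehat q^{\,2}\le2q^2e^{t^2}$.*

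PROOF. Let $\varphi$ be the standard normal density. In part 1, the Hermite expansion of the two densities $f,f'$ gives $\int(f-f')^2/\varphi\le4\sum_{d>k}t^{2d}/d!\le4p^{-4}$. Now apply the Cauchy–Schwarz inequality. In part 2, let $f$ be the density of $z$ given that the shift is active. Then $\mathbb E\widehat q^{\,2}\le2q^2\int f^2/\varphi\le2q^2e^{t^2}$. □

LEMMA 5.2.

1. *Let $\mathcal C$ be a set of at most $M$ numbers in $[-t,t]$, where $t\le1/k$. There are laws $\nu_c$, $c\in\mathcal C$, and a symmetric law $\nu_*$, all on $[-1,1]$ and with the same first $k$ moments, such that*
$$\nu_c(x\ne c)\le CMkt,\qquad\int(x-c)^2d\nu_c\le CMt.$$
2. *There are two laws $\pi_0,\pi_1$ for a pair $(x,y)\in[-1,1]^2$ under which $x$ has the same first $k$ moments, $|x-y|\le\kappa\sqrt\delta$ and $\mathbb P(y\ne0)\le\delta$. They satisfy $\mathbb E_1y-\mathbb E_0y=\delta R$, where $R\ge0$ and $1+\ell R\ge c(\kappa)r_n$.*

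PROOF. 1. Let $P$ have degree at most $k$, with $|P(x)|\le1+kx^2$ on $[-1,1]$. Then $P(x)(1-x^2)^k$ has degree at most $3k$ and is bounded by 1. By Bernstein's inequality for polynomials, its derivative is at most $4k$ in modulus on $[-1/2,1/2]$. The product rule gives $|P'|\le12k$ on $[-1/k,1/k]$.

By the Hahn–Banach and Riesz theorems, there is a signed measure $\lambda_c$ on $[-1,1]$ such that
$$\int P\,d\lambda_c=P(c)-P(0)\quad(\deg P\le k),\qquad\int(1+kx^2)\,d|\lambda_c|\le12kt.$$
Let $\Lambda$ be the sum of all the $|\lambda_c|$ and their reflections about zero. Let $\nu_c$ be the normalization of the unit mass at $c$ plus $\Lambda-\lambda_c$. Let $\nu_*$ be the normalization of the unit mass at $0$ plus $\Lambda$. These have the same first $k$ moments. The two bounds follow from $0\le\Lambda-\lambda_c\le2\Lambda$.

2. Let $\lambda=\kappa\sqrt\delta$. On the disjoint union of $[-\lambda,\lambda]$ and $[-1,1]$, use the supremum norm with weight $1/\delta$ on the first piece and weight 1 on the second. Let the function $y$ equal $0$ on the first piece and $x$ on the second. Let $R$ be the distance from $y$ to the polynomials in $x$ of degree at most $k$.

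By duality, some signed measure annihilates these polynomials and gives $y$ the integral $\delta R$, while its total variation is at most 1 overall and at most $\delta$ on the second piece. Its negative and positive parts have equal mass. Complete them to probability measures $\pi_0$ and $\pi_1$ by adding mass at the origin of the first piece.

It remains to bound $R$. As $r_n\le\ell$, we may assume $R\le1/2$. The best polynomial $P$ satisfies $|P|\le\delta R$ on $[-\lambda,\lambda]$ and $|P(x)-x|\le R$ on $[-1,1]$. Taking $x=\lambda$ shows that $\varrho=4R/\lambda\ge2$. The Bernstein–Walsh inequality gives, for complex $z$,
$$|P(z)-z|\le R\bigl(|z|+\sqrt{1+|z|^2}\bigr)^k\le Re^{k|z|}.$$
Let $M(t)$ be the maximum of $|P(\lambda(\zeta+\zeta^{-1})/2)|$ over $|\zeta|=t$. The ellipse for $t=\varrho$ encloses the point $2R$, and the ellipse for $t=e\varrho$ lies in $|z|\le11R$. Hence
$$M(1)\le\delta R,\qquad M(\varrho)\ge|P(2R)|\ge R,\qquad M(e\varrho)\le12Re^{11kR}.$$
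By Hadamard's three circles theorem, $\log M(t)$ is convex in $\log t$, so $\log(1/\delta)\le11(1+kR)\log\varrho$. Thus $r=C(\kappa)(1+\ell R)$ satisfies $r\log\{r/(\ell\sqrt\delta)\}\ge\log(1/\delta)$. By (5), $r\ge r_n$. □

Two of our constructions have the following form. Let $I_1,I_2\subset\{2,\ldots,p\}$ be disjoint sets of size $m=\lfloor(p-1)/2\rfloor$. Describe one observation $(Y,X_1,V)$, where $V$ contains covariates $2,\ldots,p$, by
$$Y\sim N(0,1),\qquad X_1=dY+N(0,1),\qquad V=aX_1+\theta Y+N(0,\Gamma),\tag{20}$$
with independent noises and $\Gamma=I+wu^T+uw^T$. Here $|d|\le1/2$ is fixed. The vectors $a,\theta,u,w$ are drawn once from a prior, with $w$ supported on $I_1$, $u$ supported on $I_2$ and $\|w\|\|u\|\le\chi\le1/2$. Completing the square in $Y$ shows that (20) is a model of the form (1), with
$$\beta/\sigma^2=(d-a^T\Gamma^{-1}\theta,\ \Gamma^{-1}\theta),\qquad\sigma^{-2}=1+d^2+\theta^T\Gamma^{-1}\theta.\tag{21}$$

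Given the samples $Y,X_1\in\mathbb R^N$, rotate $\mathbb R^N$ so that both lie in the span of the first two coordinates. Let $Z$ be the first two rows of the data matrix of $V$.

LEMMA 5.3. *Replacing $\Gamma$ by $I$ in* (20) *changes the law of the data, averaged over the prior, by at most*
$$C\chi+Ce^{-cN}+\sup\bigl(\mathbb E\exp\{2N|w^Tw'||u^Tu'|\}-1\bigr)^{1/2}$$
*in* TV. *The supremum is over $\|Y\|^2,\|X_1\|^2\le2N$. In the expectation, $Z$ is generated with $\Gamma=I$, and the primed and unprimed parameters are independent posterior draws given $Z$.*

PROOF. The norm bounds fail with probability at most $Ce^{-cN}$. Replacing $\Gamma$ by $I$ in the first two rows costs at most $C\chi$, by Pinsker's inequality. The other $N-2$ rows are $N(0,\Gamma)$. For centered normal densities,
$$\int\frac{\varphi_\Gamma\varphi_{\Gamma'}}{\varphi_I}=\det\{I-(\Gamma-I)(\Gamma'-I)\}^{-1/2}=\frac1{1-(w^Tw')(u^Tu')}.\tag{22}$$
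Raise this to the power $N-2$, and average over the two posterior draws and then over $Z$. The result is one plus the $\chi^2$ divergence incurred by replacing $\Gamma$ in the remaining rows. □

PROOF OF THEOREM 4.2. Call a quantity *negligible* if it can be made smaller than any given number by taking $\kappa$ small and then $n$ and $s$ large. For four values of $\psi$, we construct a set of variables $I_*$, a null prior and an alternative prior with these properties:

(i) Except with negligible prior probability, the model is in $\mathcal P$, with $D\cap I_*=\varnothing$ under the null and $D_\psi\cap I_*\ne\varnothing$ under the alternative.

(ii) The TV distance between the two averaged laws of the data is negligible.

Under the alternative, a valid procedure then selects a variable in $I_*$ with average probability at most $\alpha$ plus a negligible amount. This proves the conclusion with $\psi$ in place of $c\rho_n$. The four values are constant multiples of
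$$\sqrt{\ell/n},\qquad\frac sn\log\frac{p\ell}{s^2},\qquad\frac sn,\qquad\frac sn\,\ell R,$$
with $R$ from Lemma 5.2.

These suffice. The first construction works for every $s$, which settles the case of bounded $s$. The second is needed only when $s^2<p\ell$. The fourth is needed only when $s>n/\ell^{3+\gamma}$ and $s\ge p^{1/3}$, since otherwise $r_n\le C\log(e+p\ell/s^2)$.

*Part 1: the term $\sqrt{\ell/n}$.* Under the null, $Y$ and all covariates are independent standard normals. Under the alternative, one uniformly chosen covariate has correlation $h=\sqrt{\kappa\ell/N}$ with $Y$. By the identity (22), the $\chi^2$ divergence is at most $p^{-1}(1-h^2)^{-N}\le p^{2\kappa-1}$. Take $I_*=\{1,\ldots,p\}$.

*Part 2: the logarithmic term.* This refines the construction of Cai and Guo (2017). Let $h^2=\kappa N^{-1}\log(p\ell/s^2)$. For $j\in I_2$, independently let $u_j=h$ with probability $s/(4m)$ and $u_j=0$ otherwise. In (20), take $d=0$, $a=0$ and $\theta=u$.

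Under the null, $w=0$. Under the alternative, $w=e_J$ with $J$ uniform on $I_*=I_1$, provided the support of $u$ has size in $[s/8,s/3]$. Otherwise $w=0$. When $w=e_J$, we have $\|u\|^2\le\kappa$ and
$$\Gamma^{-1}u=(u-\|u\|^2e_J)/(1-\|u\|^2).$$
By (21), (i) holds with $\psi=csh^2$.

Let $O$ be the number of common nonzero coordinates of $u$ and $u'$. It is binomial, and Lemma 5.1 bounds its mean by $s^2e^{2Nh^2}/(2p)$. The two draws of $J$ agree with probability $1/m$. For $\kappa\le1/4$, the expectation in Lemma 5.3 is therefore at most
$$1+\frac1m\mathbb Ee^{2Nh^2O}\le1+\frac1m\exp\Bigl(\frac{s^2}{2p}e^{4Nh^2}\Bigr)\le1+\frac{\sqrt p}m.$$
This gives (ii).

*Part 3: the term $s/n$.* We connect $X_1$ to $Y$ through a chain of hidden factors, and cut the middle link under the null. Let $I_*=\{1\}$, $l_0=\lceil4/\gamma\rceil$ and $L=2l_0+1$. In this part only, $I_0,\ldots,I_L$ are disjoint subsets of $\{2,\ldots,p\}$ of size $m=\lfloor(p-1)/(L+1)\rfloor$. Leftover covariates are independent standard normals.

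*The priors.* Index the coordinates of $\mathbb R^{L+1}$ by $0,\ldots,L$. Let $f_l=e_l+e_{l+1}$ for $l<L$, and $f_L=e_L$. Under the null, replace $f_{l_0}$ by $0$. Put $t=c_1s/n$ with $c_1$ small. Define $v\in\mathbb R^{L+1}$ and $b\in\mathbb R$ by
$$v_0=0,\qquad\Bigl(I+\kappa\sum_lf_lf_l^T\Bigr)v=be_0+\kappa te_L.\tag{23}$$
Rows $1,\ldots,L$ form a tridiagonal system whose matrix is at least $I$. They determine $v$, with $\|v\|\le\kappa t$, and row $0$ gives $b=\kappa v_1$. Under the null the system splits in two, so $b=0$. Under the alternative, Cramer's rule gives $|b|\ge2^{-L}\kappa^{L+1}t$.

Let $\bar c_l=f_l^Tv-t1\{l=L\}$, so that $|\bar c_l|\le2t\le1/k$. Apply part 1 of Lemma 5.2 to the numbers $\bar c_l$ from both hypotheses together. Let $h^2=\kappa\ell/N$ and $q=N/(m\ell)$, so that $mqh^2=\kappa$.

Independently for each $j\in I_l$, let $a_j$ equal $h$ or $-h$ with probability $q/2$ each and $0$ otherwise, and let $x_j\sim\nu_{\bar c_l}$ be independent of $a_j$. Let $A$ be the matrix whose row $j\in I_l$ is $a_jf_l^T$. Set
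$$\mu_j=a_j(x_j-\bar c_l),\qquad\theta=\mu+Av,\qquad d=be_0+A^T\mu-v.$$
Thus $\theta_j=a_j(x_j+t1\{l=L\})$. One observation is generated from independent standard normal $Y$, $G$ and $\xi$ by
$$F=dY+G,\qquad X_1=F_0,\qquad V=AF+\theta Y+\xi.\tag{24}$$

*Verification of (i).* The covariate vector equals $\vartheta Y+(G_0,AG+\xi)$, where $\vartheta=(d_0,Ad+\theta)$. Let $\Gamma$ be the covariance of the second term. Since $be_0+A^T\mu=d+v$ and $v_0=0$,
$$\Gamma(b,\mu)=\bigl(d_0,\ A(d+v)+\mu\bigr)=\vartheta.$$
Hence $\beta=\sigma^2(b,\mu)$ and $\sigma^{-2}=1+\vartheta^T\Gamma^{-1}\vartheta$.

The number of nonzero $\mu_j$ is a sum of independent indicators with mean at most $C(N/\ell)kt\le s/2$, if $c_1$ is small. Each $x_j$ has mean zero, so (23) gives $\mathbb Ed=0$. By Lemma 5.2,
$$N\,\mathbb E\|d\|^2\le CNmqh^4t\le C\kappa^2,\qquad\mathbb E(\|A\|_F^2+\|\theta\|^2)\le C\kappa.\tag{25}$$
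So, outside an event of negligible probability, $|D|\le s$, $\Sigma$ is close to $I$ and $\sigma\ge1/2$. This proves (i) with $\psi=|b|/2$.

*Simplifying the laws.* Under each hypothesis we make four changes, each with negligible cost in TV. Now $Y$ and $F_l$ denote vectors of sampled values, and we condition on a $Y$ with $\|Y\|^2\le2N$ after the first change.

1. Set $d=0$ in (24). The Kullback–Leibler cost is $N\mathbb E\|d\|^2/2$, which is controlled by (25).
2. Replace each $\nu_{\bar c_l}$ by $\nu_*$. The columns of $V$ are now independent given $Y$ and the factors, so Lemma 5.1 bounds the cost by $1/p$.
3. Rotate $\mathbb R^N$ so that $Y$ lies along the first axis, and delete the term $AF$ from the first row. This costs at most $C(\mathbb E\|A\|_F^2)^{1/2}$. The first coordinates of the factors are then irrelevant, and we regard $F_l$ as a vector in $\mathbb R^{N-1}$.
4. Condition each $F_l$ on $\|F_l\|^2\le2N$. The cost is exponentially small.

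Next reveal $F_L$, which can only increase TV. Block $I_L$ then has the same conditional law under both hypotheses and can be discarded. For $j\in I_l$ with $l<L$, the first entry of column $j$ is $a_jx_j\|Y\|$ plus noise. Its other entries form the vector $a_j\Phi$ plus noise, where $\Phi=F_l+F_{l+1}$. The hypotheses now differ only in that $\Phi=0$ in block $l_0$ under the null.

Let $Q$ be the law of a block when $\Phi=0$, and let $\mathcal L_\Phi$ be its likelihood ratio with respect to $Q$. Since $\nu_*$ is symmetric, the first entry carries no information on the sign of $a_j$. A column $(z,\zeta)$ therefore contributes the factor
$$1+\widehat q(z)\{e^{-h^2\|\Phi\|^2/2}\cosh(h\Phi^T\zeta)-1\},$$
where $\widehat q(z)=\mathbb P(a_j\ne0\mid z)$. Consequently
$$\mathbb E_Q\mathcal L_\Phi\mathcal L_{\Phi'}=\bigl[1+\mathbb E\widehat q^{\,2}\{\cosh(h^2\Phi^T\Phi')-1\}\bigr]^m\le\exp\{2\kappa^2p^{10\kappa}(\Phi^T\Phi')^2/m\}.$$
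Here we used Lemma 5.1, $\cosh y-1\le y^2e^{|y|}$ and $|h^2\Phi^T\Phi'|\le8\kappa\ell$. Write $\mathcal K(F,F')=(F^TF')^2/(48N)$ and $\lambda=p^{-\gamma/4}$. Since $N/m\le Cp^{-\gamma/2}$, for small $\kappa$ and large $n$,
$$\mathbb E_Q\mathcal L_\Phi\mathcal L_{\Phi'}\le\exp\Bigl\{\lambda\sum_{i,i'\in\{l,l+1\}}\mathcal K(F_i,F'_{i'})\Bigr\}.\tag{26}$$

*Loss of information along the chain.* For $l\le l_0$, let $\Pi_l$ be the posterior law of $F_l$ given $F_0$ and blocks $0,\ldots,l-1$. Define
$$\Psi_l=\log\iint e^{\mathcal K(F,F')}\,\Pi_l(dF)\,\Pi_l(dF').$$
Then $\Psi_0\le N$. We claim that, for $l<l_0$,
$$\mathbb E\Psi_{l+1}\le\log3+\lambda\,\mathbb E\Psi_l.\tag{27}$$

Condition on $F_0$ and the earlier blocks. Block $l$ has density $\overline{\mathcal L}$ with respect to $Q$, obtained by averaging $\mathcal L_\Phi$ over $F_l\sim\Pi_l$ and over $F_{l+1}$ from its prior. By Bayes' formula and (26),
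$$\mathbb E(\overline{\mathcal L}e^{\Psi_{l+1}})=\mathbb E_Q(\overline{\mathcal L}^{\,2}e^{\Psi_{l+1}})\le\mathbb E\exp\Bigl\{\mathcal K(F_{l+1},F'_{l+1})+\lambda\sum_{i,i'}\mathcal K(F_i,F'_{i'})\Bigr\}.$$
On the right, the four vectors are independent, with $F_l,F_l'$ drawn from $\Pi_l$ and $F_{l+1},F_{l+1}'$ from the prior.

For fixed $F$ with $\|F\|^2\le2N$, a normal integral gives $\mathbb E\exp\{6\mathcal K(F,F_{l+1})\}\le2\sqrt2<3$. Given $F_l$ and $F_l'$, apply Hölder's inequality to the three kernels that involve $F_{l+1}$ or $F_{l+1}'$. Each has coefficient at most 2. The right side is thus at most
$$3\,\mathbb Ee^{\lambda\mathcal K(F_l,F_l')}\le3e^{\lambda\Psi_l}.$$
Jensen's inequality now gives $\mathbb E\log\overline{\mathcal L}+\mathbb E\Psi_{l+1}\le\log3+\lambda\Psi_l$. The first term is a Kullback–Leibler divergence and so is nonnegative. This proves (27).

Since $\lambda^{l_0}N\le1$, we get $\mathbb E\Psi_{l_0}\le3$. The same argument, started from $F_L$, gives $\mathbb E\Psi'\le3$ for the corresponding quantity of the posterior of $F_{l_0+1}$.

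*Verification of (ii).* The data outside block $l_0$ have the same law under both hypotheses. Given these data, $F_{l_0}$ and $F_{l_0+1}$ are independent and have the two posteriors just considered. The kernel $e^{\mathcal K}$ is positive semidefinite, so its integral against the product of these posteriors is at most $\exp\{(\Psi_{l_0}+\Psi')/2\}$.

By (26), Hölder's inequality and $4\lambda\le1$, the conditional likelihood ratio of block $l_0$ satisfies
$$\log\mathbb E_Q\overline{\mathcal L}^{\,2}\le2\lambda(\Psi_{l_0}+\Psi').$$
The left side bounds the conditional Kullback–Leibler divergence. The total divergence is therefore at most $12\lambda$, which proves (ii).

*Part 4: the term $s\ell R/n$.* Here $p\ge n^{3/2+\gamma}$, $s\ge n/\ell^4$ and $s\ge p^{1/3}$. Return to (20), with $I_*=\{1\}$ and $h^2=\kappa\ell/N$. Draw $u$ as in Part 2, using this $h$.

Independently for $j\in I_1$, let $a_j=h$ with probability $n/(4m\ell)$ and $a_j=0$ otherwise. Draw $(x_j,y_j)$ independently of $a_j$, from $\pi_0$ under the null and from $\pi_1$ under the alternative. Set
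$$\theta=(a_jx_j)_{j\in I_1}+u,\qquad d=\kappa\,\mathbb E_0y/12.$$
Under hypothesis $i\in\{0,1\}$, the following hold except with negligible probability:

- The support of $u$ has size in $[s/8,s/3]$, and that of $a$ has size in $[n/(8\ell),n/\ell]$.
- At most $s/3$ of the $a_jy_j$ are nonzero.
- $|\sum_ja_j^2y_j-\kappa\,\mathbb E_iy/12|\le h^2s^{2/3}$.

If any of these fails, set $w=0$. Otherwise let $\mu_j=a_j(y_j-t)$ on the first $\lfloor s/4\rfloor$ points of the support of $a$, and $\mu_j=a_jy_j$ elsewhere on $I_1$. Choose $t$ so that $a^T\mu=\kappa\,\mathbb E_iy/12$ exactly. Then $|t|\le5s^{-1/3}\le\kappa\sqrt\delta$. The vector $g=\theta-u-\mu$ satisfies
$$|g_j|\le2\kappa\sqrt\delta\,a_j,\qquad\|g\|\le6\kappa\|u\|,\qquad\text{and also}\quad\|\mu\|\le6\|u\|.$$

Let $\varsigma\ge1/2$ solve $\varsigma^2-\varsigma+g^T\mu/\|u\|^2=0$, and put $w=g/(\varsigma\|u\|^2)$. Then $\|w\|\|u\|\le12\kappa$, and multiplying out gives $\Gamma(\mu+\varsigma u)=\theta$. By (21), $\beta$ is $s$-sparse. Moreover $\beta_1=0$ under the null, and $|\beta_1|=\sigma^2\kappa\delta R/12$ under the alternative. For small $\kappa$, $\Sigma$ is close to $I$ and $\sigma\ge1/2$. This proves (i).

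If $\Gamma$ is replaced by $I$, the two laws of the data are within $1/p+Ce^{-cN}$ in TV, by moment matching and Lemma 5.1. It remains to apply Lemma 5.3 under each hypothesis. Let $O$ be the number of common nonzero coordinates of $a+u$ and $a'+u'$. The bounds above give
$$2N|w^Tw'||u^Tu'|\le C\kappa^2\ell\,O\min(O/s,1).$$
The variable $O$ is a sum of independent indicators. By Lemma 5.1,
$$\mathbb EO\le n^2p^{8\kappa-1}\le\ell^2\sqrt s\,p^{8\kappa-\gamma/3}.$$
For $j\ge\sqrt s/\ell$ and small $\kappa$, it follows that $\mathbb P(O=j)\le(e\,\mathbb EO/j)^j\le p^{-\gamma j/4}$. The expectation in Lemma 5.3 is thus at most
$$\exp(C\kappa^2/\ell)+\sum_{j\ge1}p^{(C\kappa^2-\gamma/4)j}\longrightarrow1.$$
This proves (ii) and completes the proof. □

**6. Discussion.** Screen and clean can control the type I error without any assumption that screening finds the true variables. With a bias correction in the cleaning stage, it detects coefficients at the smallest possible order under (12). For $\sqrt{p\log p}\le s\le n/(\log p)^{3+\gamma}$, the debiased lasso bound can be improved by exactly a factor of order $\log p$.

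Two ranges are not settled. When both conditions in (12) fail, our upper and lower bounds differ by a factor of order at most $r_n\le\log p$. When $p=n^{1+o(1)}$, the chain in Part 3 would need to grow with $n$, and we do not determine the limit.

The procedure needs bounds on the sparsity and on the spectrum of $\Sigma$, and its constants have not been optimized. Best subset regression and condition (9) both involve a search over sparse supports. Whether a polynomial-time method can improve on (3) for general $\Sigma$ remains open.
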